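# From nilpotent to abelian quotients: elementary amenable Kähler groups and the Johnson filtrations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that an elementary amenable fundamental group of a compact Kähler manifold, or of a normal complex algebraic variety, is virtually nilpotent. The main step holds for all groups: the kernel of a surjection onto a finitely generated nilpotent group $N$ is of type $\mathrm F_d$ if and only if the kernel of the induced surjection onto $N^{\mathrm{ab}}$ is. It follows that every term of the lower central series and of the Johnson filtration of the Torelli group is finitely generated in every genus $g\ge4$. The same holds for $\mathrm{IA}_n$ with $n\ge4$.

## 1. Introduction

Write $G'=[G,G]$, $\gamma_1G=G$ and $\gamma_{k+1}G=[G,\gamma_kG]$. A group is of *type* $\mathrm F_d$ if it has a classifying complex with finite $d$-skeleton. Thus $\mathrm F_1$ means finitely generated and $\mathrm F_2$ means finitely presented. A group is *large* if a subgroup of finite index surjects onto a non-abelian free group.

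The *elementary amenable* groups form the smallest class that contains all finite groups and all abelian groups and is closed under extensions and directed unions. This class is also closed under subgroups and quotients [Ch]. All manifolds and varieties are connected.

### Kähler groups

Arapura and Nori [AN] proved that polycyclic Kähler groups are virtually nilpotent. They proved the same for fundamental groups of normal varieties that are solvable and linear over $\mathbb Q$. After work of Campana [Ca2], Delzant [De] proved that all solvable Kähler groups are virtually nilpotent. Rogov [Ro] extended this to smooth quasi-projective varieties. For amenable Kähler groups it is known that the commutator subgroup is finitely generated [FV, Li].

The solvable case rests on a theorem of Groves: a finitely generated solvable group that is not virtually nilpotent has a virtually metabelian quotient that is not virtually nilpotent. This fails for elementary amenable groups. For example, Houghton's group $H_3$ is finitely presented, elementary amenable and not virtually nilpotent, but all its virtually solvable quotients are virtually abelian.

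We settle the elementary amenable case.

**Theorem A.** *Let $G$ be the fundamental group of a compact Kähler manifold or of a normal complex algebraic variety. Then exactly one of the following holds.*

1. *$G$ is large.*
2. *Whenever $K\lhd G$ and $G/K$ is elementary amenable, $G/K$ is virtually nilpotent and $K$ is finitely generated.*

*In particular, if $G$ is elementary amenable, then it is virtually nilpotent.*

To my knowledge, for singular varieties this is new even when $G$ is solvable.

The strategy resembles Hasegawa's classification of Kähler solvmanifolds [Ha], which has two steps. First, the Arapura–Nori theorem replaces a polycyclic group by a nilpotent one on a finite cover. Second, the nilpotent case reduces to the abelian case, because Kähler nilmanifolds are tori.

The second step fails without asphericity, since there are nilpotent Kähler groups that are not virtually abelian [Ca1]. We show that for finiteness properties a reduction from nilpotent to abelian nevertheless holds, in every group.

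**Theorem B.** *Let $K$ be a normal subgroup of a group $G$ such that $G/K$ is finitely generated and nilpotent, and let $d\ge1$. Then $K$ is of type $\mathrm F_d$ if and only if $KG'$ is of type $\mathrm F_d$.*

*In particular, if $G$ and $G'$ are finitely generated, then $\gamma_kG$ is finitely generated for every $k$.*

Theorem A is proved by alternating the Arapura–Nori step with Theorem B.

Finiteness properties of subgroups containing $G'$ are governed by the invariants of Bieri, Neumann, Strebel and Renz [BNS, BR, Re]. For nilpotent quotients, Klinge [Kl] characterised finite generation of the kernel by a larger invariant, defined on a space of partial orders. See also [Kuc] for fibre products over virtually nilpotent groups. Theorem B shows that the classical invariants of $G$ already suffice for all nilpotent quotients.

### The Johnson filtrations

Let $\mathcal I_g^b$ be the Torelli group of a surface of genus $g$ with $b\in\{0,1\}$ boundary components. Let $\mathrm{IA}_n$ be the group of automorphisms of the free group of rank $n$ that act trivially on its abelianisation. Let $\pi$ denote the fundamental group of the surface, or the free group.

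The $k$-th term of the *Johnson filtration* is the kernel of the action on $\pi/\gamma_{k+1}\pi$, where the outer action is used for closed surfaces. It contains $\gamma_k\mathcal I_g^b$, respectively $\gamma_k\mathrm{IA}_n$.

Ershov and He [EH] proved that $(\mathrm{IA}_n)'$ is finitely generated for $n\ge4$, and that $(\mathcal I_g^b)'$ is finitely generated for $g\ge12$. Church, Ershov and Putman [CEP] improved the latter to $g\ge4$. For $k\ge3$ they proved finite generation of:

- $\gamma_k\mathcal I_g^b$ and the $k$-th Johnson subgroup, for $g\ge2k-1$;
- $\gamma_k\mathrm{IA}_n$, for $n\ge4k-3$;
- the $k$-th Johnson subgroup of $\mathrm{IA}_n$, for $n\ge2k+3$.

See [Kun] for a recent survey. For a fixed surface or free group, these results cover only finitely many terms. Theorem B removes the dependence on $k$.

**Theorem C.** *Let $G=\mathcal I_g^b$ with $g\ge4$ and $b\in\{0,1\}$, or let $G=\mathrm{IA}_n$ with $n\ge4$. For every $k\ge1$, every subgroup of $G$ containing $\gamma_kG$ is finitely generated. In particular, all terms of the lower central series and of the Johnson filtration are finitely generated.*

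We do not settle the cases $g=3$ and $n=3$, nor the case of arbitrary amenable Kähler groups.

## 2. Distorted characters

We use the following standard facts [Ge, Chapter 7]. Type $\mathrm F_d$ passes to subgroups of finite index and is closed under extensions. Finitely generated nilpotent groups, and all their subgroups, are of type $\mathrm F_d$ for every $d$.

We also use **Brown's criterion** ([Br]; [Ge, §7.4]). Let $L$ act freely on a $(d-1)$-connected $L$-CW complex that is an increasing union of $L$-cocompact subcomplexes $Y_1\subset Y_2\subset\cdots$. Suppose that for each $i$ there is $j\ge i$ such that every map $S^q\to Y_i$ with $0\le q<d$ is null-homotopic in $Y_j$. Then $L$ is of type $\mathrm F_d$.

Throughout this section, $M$ is a group of type $\mathrm F_d$ and $\chi:M\to\mathbb Z$ is a surjective homomorphism. Let $E$ be the universal cover of a $K(M,1)$ with finite $d$-skeleton, and put $Y=E^{(d)}$. Choose a continuous function $h:E\to\mathbb R$ with
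$$h(mx)=h(x)+\chi(m)\qquad(m\in M,\ x\in E).$$
Since $M\backslash Y$ is compact, every continuous $M$-invariant real function on $Y$ is bounded.

The first lemma is a form of the criterion of Bieri and Renz [BR, Re]. We include a proof.

**Lemma 2.1.** *Suppose there are $M$-equivariant cellular maps $P_+,P_-:E\to E$ such that*
$$h(P_+y)\ge h(y)+1,\qquad h(P_-y)\le h(y)-1\qquad\text{for all }y\in Y.$$
*Then $L=\ker\chi$ is of type $\mathrm F_d$.*

*Proof.* Since $E$ is contractible and the action is free, there are equivariant cellular homotopies $H_\pm:E\times[0,1]\to E$ from the identity to $P_\pm$. Define a continuous equivariant map $\Phi:Y\times\mathbb R\to E$ by
$$\Phi\bigl(y,\pm(j+s)\bigr)=H_\pm(P_\pm^{\,j}y,s)\qquad(j=0,1,2,\dots;\ 0\le s\le1).$$

Let $u(y,t)$ equal $h(\Phi(y,t))$ for $t\in\mathbb Z$, and extend it linearly in $t$ between consecutive integers. The function $u$ is continuous and $L$-invariant. Its slopes in $t$ are at least $1$, because $P_\pm$ preserve $Y$. Hence $u(y,\cdot)$ has a unique zero $\tau(y)$, and $\tau:Y\to\mathbb R$ is continuous and $L$-invariant.

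Put $r(y)=\Phi(y,\tau(y))$. Then $(y,s)\mapsto\Phi(y,s\tau(y))$ is an $L$-equivariant homotopy from the inclusion $Y\to E$ to $r$.

Let $D$ bound $|h\circ P_\pm-h|$ on $Y$, and put $W=\{y\in Y:|h(y)|\le D\}$. The quotient $L\backslash W$ is compact. If $\tau(y)=\pm(j+s)$, then
$$|h(P_\pm^{\,j}y)|=|u(y,\pm j)-u(y,\tau(y))|\le D .$$
Therefore $r(Y)\subset H_+(W\times[0,1])\cup H_-(W\times[0,1])$, and this set has compact image in $B=L\backslash E$.

So the inclusion $B^{(d)}\to B$ is homotopic to a map into a finite subcomplex. By cellular approximation we may assume that the homotopy is cellular and that its final map has image in a finite subcomplex $Z\subset B^{(d)}$. Lift this homotopy to $Y$, starting at the inclusion, and again call its final map $r$.

Exhaust $B^{(d)}$ by finite subcomplexes $B_1\subset B_2\subset\cdots$, with preimages $Y_i\subset Y$. Given $i$, choose $j\ge i$ such that $B_j$ contains $Z$ and the track of $B_i^{(d-1)}$ under the homotopy.

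Consider a sphere of dimension $q<d$ in $Y_i$. We may assume that it lies in $Y_i^{(d-1)}$. It bounds a disc in $Y$, since $Y$ is $(d-1)$-connected. It is homotopic in $Y_j$ to its image under $r$, and that image bounds the image of the disc under $r$, which lies in $Y_j$. Brown's criterion now applies. ∎

The next lemma is the new ingredient.

**Lemma 2.2.** *Suppose that $M$ is normal in a group $G$ and that $\chi(gmg^{-1})=\chi(m)$ for all $g\in G$ and $m\in M$. Suppose there are a finite set $S=S^{-1}\subset G$ and elements $w_j\in M$, with $w_j$ a product of $\ell_j\ge1$ elements of $S$, such that*
$$\chi(w_j)/\ell_j\to\infty .$$
*Then $\ker\chi$ is of type $\mathrm F_d$.*

*Proof.* For $s\in S$, realise conjugation by $s$ by a cellular self-map of $M\backslash E$. Lifting gives a cellular map $f_s:E\to E$ with
$$f_s(mx)=(sms^{-1})f_s(x)\qquad(m\in M,\ x\in E).$$
Since $\chi(sms^{-1})=\chi(m)$, the function $h\circ f_s-h$ is $M$-invariant. So there is a constant $C$ such that
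$$|h(f_sy)-h(y)|\le C\qquad(s\in S,\ y\in Y).$$

Let $w=s_1\cdots s_\ell$ be an element of $M$, with each $s_i\in S$. Put $F=f_{s_1}\circ\cdots\circ f_{s_\ell}$. Then $F(mx)=(wmw^{-1})F(x)$. Each $f_s$ preserves $Y$, so $|h\circ F-h|\le C\ell$ on $Y$.

Since $w\in M$, we can define a cellular map $P_w:E\to E$ by $P_w(x)=w^{-1}F(x)$. It is $M$-equivariant, because
$$P_w(mx)=w^{-1}(wmw^{-1})F(x)=mP_w(x).$$
Moreover,
$$\bigl|h(P_wy)-h(y)+\chi(w)\bigr|\le C\ell\qquad(y\in Y).$$

Choose $j$ with $\chi(w_j)\ge C\ell_j+1$. The element $w_j^{-1}$ is also a product of $\ell_j$ elements of $S$. The maps $P_-=P_{w_j}$ and $P_+=P_{w_j^{-1}}$ satisfy the hypothesis of Lemma 2.1. ∎

## 3. Proofs of Theorems B and C

**Proof of Theorem B.** The group $KG'/K$ is finitely generated and nilpotent. So if $K$ is of type $\mathrm F_d$, then so is $KG'$.

Conversely, suppose that $KG'$ is of type $\mathrm F_d$. Put $K_i=K\gamma_iG$, so that $K_2=KG'$ and $K_i=K$ for large $i$. It suffices to show, for $i\ge2$, that if $K_i$ is of type $\mathrm F_d$ then so is $K_{i+1}$.

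The group $K_i/K_{i+1}$ is finitely generated and central in $G/K_{i+1}$. Choose a chain
$$K_i=M_0\ge M_1\ge\cdots\ge M_r=K_{i+1}$$
with cyclic successive quotients. By centrality, each $M_t$ is normal in $G$, and $G$ acts trivially on $M_t/M_{t+1}$.

Assume that $M_t$ is of type $\mathrm F_d$. If $M_t/M_{t+1}$ is finite, then $M_{t+1}$ is of type $\mathrm F_d$. Otherwise $M_{t+1}$ is the kernel of a $G$-invariant surjection $\chi:M_t\to\mathbb Z$. Choose $m\in M_t$ with $\chi(m)=1$.

Since $i\ge2$, we can write
$$m\equiv[a_1,b_1]\cdots[a_q,b_q]\pmod{K_{i+1}},$$
where $a_\nu,b_\nu\in G$ and each commutator $[a_\nu,b_\nu]$ lies in $\gamma_iG$. These commutators are central modulo $K_{i+1}$. In any group, if $[a,b]$ is central then $[a^j,b^j]=[a,b]^{j^2}$. Hence
$$w_j:=[a_1^{\,j},b_1^{\,j}]\cdots[a_q^{\,j},b_q^{\,j}]\equiv m^{j^2}\pmod{K_{i+1}} .$$

Thus $w_j\in M_t$ and $\chi(w_j)=j^2$. On the other hand, $w_j$ is a product of $4qj$ elements of the fixed finite set $\{a_\nu^{\pm1},b_\nu^{\pm1}\}$. By Lemma 2.2, $M_{t+1}$ is of type $\mathrm F_d$. Induction on $t$ and then on $i$ proves the equivalence.

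For the last assertion, take $d=1$ and $K=\gamma_kG$ with $k\ge2$. ∎

**Proof of Theorem C.** The group $G$ is finitely generated, by theorems of Johnson and Magnus. The group $G'$ is finitely generated by [CEP, Theorem A] for $\mathcal I_g^b$ with $g\ge4$, and by [EH] for $\mathrm{IA}_n$ with $n\ge4$ (see also [CEP, Theorem D]). By Theorem B, every $\gamma_kG$ is finitely generated.

If $\gamma_kG\le J\le G$, then $J/\gamma_kG$ is a subgroup of a finitely generated nilpotent group. So $J$ is finitely generated. ∎

**Remark 3.1.** For any finitely generated group $G$, Theorem B shows that either all the groups $\gamma_kG$ with $k\ge2$ are of type $\mathrm F_d$, or none is. So for $g=3$ and $n=3$, finite generation of any deeper term is equivalent to finite generation of the commutator subgroup.

**Remark 3.2.** Theorem B is false for polycyclic quotients. Let $G$ be the figure-eight knot group and $K=G''$. Then $G/K\cong\mathbb Z^2\rtimes\mathbb Z$, and $KG'=G'$ is free of rank two, but $K$ is not finitely generated. This is why the next section needs the passage from polycyclic to nilpotent at every stage.

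## 4. Elementary amenable quotients

The following statement replaces the theorem of Groves.

**Proposition 4.1.** *Let $G$ be a finitely generated group. Suppose that for every subgroup $H$ of finite index:*

- *(a) $H'$ is finitely generated;*
- *(b) $H/H''$ is virtually nilpotent.*

*If $K\lhd G$ and $G/K$ is elementary amenable, then $G/K$ is virtually nilpotent and $K$ is finitely generated.*

*Proof.* **Step 1. Every virtually polycyclic quotient $P$ of $G$ is virtually nilpotent.**

By a theorem of Mal'cev [Rb, 15.1.6], $P$ has a subgroup $P_1$ of finite index such that $P_1'$ is nilpotent. By (b), $P_1/P_1''$ is virtually nilpotent. Its Fitting subgroup $P_2/P_1''$ is therefore nilpotent and of finite index. It contains the abelian normal subgroup $P_1'/P_1''$.

P. Hall's criterion [Rb, 5.2.10] says that if $N\lhd Q$ and both $N$ and $Q/N'$ are nilpotent, then $Q$ is nilpotent. Taking $N=P_1'$ and $Q=P_2$ shows that $P_2$ is nilpotent.

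**Step 2. If $K_0\lhd G$ and $G/K_0$ is virtually nilpotent, then $K_0$ is finitely generated.**

Choose $H\ge K_0$ of finite index in $G$ with $H/K_0$ nilpotent. By (a), $H'$ is finitely generated. So is $K_0H'/H'$, as a subgroup of $H^{\mathrm{ab}}$. Hence $K_0H'$ is finitely generated, and Theorem B applies to $K_0\lhd H$.

**Step 3. Induction over the elementary amenable groups.**

Let $\mathcal K$ be the set of subgroups $J\le G$ that contain some $K_0\lhd G$ with $G/K_0$ virtually nilpotent. Every $J\in\mathcal K$ is finitely generated, because both $K_0$ (by Step 2) and $J/K_0$ are.

Let $\mathcal C$ be the class of groups $Q$ such that $\ker\psi\in\mathcal K$ for every $J\in\mathcal K$ and every homomorphism $\psi:J\to Q$. We check that $\mathcal C$ contains all elementary amenable groups. Fix $J$, $K_0$ and $\psi:J\to Q$ as above.

*Abelian groups.* If $Q$ is abelian, then $\ker\psi$ contains $K_0'$, which is normal in $G$. Since $K_0$ is finitely generated, $G/K_0'$ is virtually polycyclic. By Step 1 it is virtually nilpotent, so $\ker\psi\in\mathcal K$.

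*Finite groups.* If $Q$ is finite, let $K_1$ be the intersection of the kernels of all homomorphisms $K_0\to Q$. Since $K_0$ is finitely generated, $K_1$ is a characteristic subgroup of finite index in $K_0$. So $K_1\lhd G$, and $G/K_1$ is virtually polycyclic, hence virtually nilpotent. As $K_1\le\ker\psi$, we get $\ker\psi\in\mathcal K$.

*Extensions.* Suppose that $Q_1\lhd Q$ and that $Q_1$ and $Q/Q_1$ lie in $\mathcal C$. Then $J_1=\psi^{-1}(Q_1)$ lies in $\mathcal K$. Hence so does $\ker\psi=\ker(J_1\to Q_1)$.

*Directed unions.* Suppose that $Q$ is a directed union of subgroups lying in $\mathcal C$. Since $J$ is finitely generated, one of them contains $\psi(J)$. So $\ker\psi\in\mathcal K$.

Thus $G/K\in\mathcal C$. Taking $J=G$ and $\psi$ the quotient map gives $K\in\mathcal K$, which is the assertion. ∎

## 5. Proof of Theorem A

### Results used

For a finitely generated group $G$, let $\Sigma(G)$ be the set of nonzero homomorphisms $\chi:G\to\mathbb R$ such that $\{\chi\ge0\}$ spans a connected subgraph of a Cayley graph of $G$. This does not depend on the finite generating set. It follows from the definition that if $p:\Gamma\to G$ is a surjection of finitely generated groups and $\chi\circ p\in\Sigma(\Gamma)$, then $\chi\in\Sigma(G)$.

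A *fibration* is a surjective holomorphic map onto a smooth curve with connected general fibre. It is required to be algebraic in the quasi-projective case.

An *orbicurve group* is a group of the form
$$\pi_1(C^\circ)\big/\langle\!\langle\,\mu_c^{m_c}:c\in C\setminus C^\circ\,\rangle\!\rangle .$$
Here $C$ is a smooth algebraic curve, $C^\circ$ is the complement of a finite set, $\mu_c$ is a small loop around $c$, and $m_c\ge1$. If the orbifold Euler characteristic is negative, the orbicurve is *hyperbolic* and the group is large. Otherwise the group is virtually abelian.

**(I)** [BNS, Theorem B1]. Let $G$ be finitely generated and $G'\le N\le G$. Then $N$ is finitely generated if and only if every nonzero $\chi:G\to\mathbb R$ vanishing on $N$ lies in $\Sigma(G)$.

**(II)** [De, Théorème 1.1], [Ro, Theorem A]. Let $V$ be a compact Kähler manifold or a smooth quasi-projective variety, and let $\chi:\pi_1(V)\to\mathbb R$ be nonzero. Then $\chi\notin\Sigma(\pi_1(V))$ if and only if there is a fibration of $V$ over a hyperbolic orbicurve such that $\chi$ factors through the induced surjection onto the orbicurve group.

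**(III)** [AN]. Let $H$ be the fundamental group of a compact Kähler manifold or of a normal variety. If $H'$ is finitely generated, then $H/H''$ is virtually nilpotent.

For Kähler manifolds, (III) follows from [AN, Theorem 4.9]; see also [De, Lemme 3.1]. For normal varieties, the main theorem of [AN, §3] concerns any quotient of $H$ by a term of its derived series. If that quotient has finite rank, it has a subgroup of finite index that is an extension of a nilpotent group by a torsion group. In (III) the group $H/H''$ is polycyclic, so it has finite rank and the torsion group is finite. This gives (III).

For Theorem A, the preprint [Ro] is needed only for varieties that are not complete.

### Finite generation of the commutator subgroup

**Proposition 5.1.** *Let $X$ be a compact Kähler manifold or a normal complex algebraic variety. If $G=\pi_1(X)$ is not large, then $G'$ is finitely generated.*

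*Proof.* For compact Kähler manifolds this follows at once from (I) and (II).

Let $X$ be a normal variety. By Chow's lemma and resolution of singularities, there is a proper birational morphism $p:V\to X$ with $V$ smooth and quasi-projective. Its fibres are projective, and they are connected by Zariski's main theorem. Put $\Gamma=\pi_1(V)$.

**Step 1. The map $p_*:\Gamma\to G$ is surjective, and its kernel is the normal subgroup $J$ generated by the images of the fundamental groups of the fibres of $p$.**

Since $p$ is proper and surjective with connected fibres, connected coverings of $X$ pull back to connected coverings of $V$. This gives surjectivity. Clearly $J\le\ker p_*$.

The regular covering of $V$ with group $\Gamma/J$ is trivial over each fibre of $p$, hence over a neighbourhood of that fibre. By properness, every point of $X$ has an open neighbourhood $U$ such that the covering is trivial over $p^{-1}(U)$. The transition functions between these trivialisations are constant on the connected fibres of $p$, so they descend to $X$. The covering is therefore pulled back from $X$, and $\ker p_*\le J$.

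**Step 2. Let $f:V\to C$ be a fibration, and let $R\le\Gamma$ be the image of the fundamental group of a general fibre. Then $p_*R$ is a finitely generated normal subgroup of $G$, and $G/p_*R$ is virtually abelian.**

The group $R$ is finitely generated, since the fibre is an algebraic variety. Choose a cofinite subset $C^\circ\subset C$ over which $f$ is a topological fibre bundle.

The map $\pi_1(f^{-1}C^\circ)\to\Gamma$ is surjective. Its kernel is normally generated by meridians of the irreducible components of the removed fibres. A meridian of a component of multiplicity $e$ over $c$ maps to a conjugate of $\mu_c^e$ in $\pi_1(C^\circ)$. By the homotopy exact sequence of the bundle, $R$ is normal in $\Gamma$ and $\Lambda=\Gamma/R$ is an orbicurve group. Here $m_c$ is the greatest common divisor of the multiplicities over $c$.

By Step 1, $G/p_*R$ is obtained from $\Lambda$ by killing the images of the groups $\pi_1(T)$, where $T$ runs over the fibres of $p$. There are two cases.

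*Suppose that $f$ is nonconstant on some $T$.* Then $T$ contains an irreducible projective curve whose normalisation maps finitely onto $C$. This map is a finite covering over a cofinite subset of $C^\circ$. Hence the image of $\pi_1(T)$ has finite index in $\Lambda$, and $G/p_*R$ is finite.

*Suppose that every $T$ lies in a fibre $f^{-1}(c)$.* For a small disc $\Delta$ around $c$, the map
$$\pi_1\bigl(f^{-1}(\Delta\setminus\{c\})\bigr)\to\pi_1\bigl(f^{-1}\Delta\bigr)$$
is surjective. So the image of $\pi_1(T)$ in $\Lambda$ is conjugate into $\langle\mu_c\rangle$, and it is trivial if $c\in C^\circ$. Killing these images replaces each $m_c$ by a divisor of $m_c$. Thus $G/p_*R$ is an orbicurve group. It is not large, because $G$ is not. So it is virtually abelian.

**Step 3. Conclusion.**

Suppose that some nonzero $\chi:G\to\mathbb R$ is not in $\Sigma(G)$. Then $\chi\circ p_*\notin\Sigma(\Gamma)$. By (II), there is a fibration of $V$ for which $\chi$ vanishes on $p_*R$.

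By Step 2, $p_*R$ is finitely generated, and $\ker\chi/p_*R$ is a subgroup of a finitely generated virtually abelian group. So $\ker\chi$ is finitely generated, and (I) gives $\chi\in\Sigma(G)$. This is a contradiction.

Hence every nonzero character lies in $\Sigma(G)$. By (I), $G'$ is finitely generated. ∎

### End of the proof

Suppose that $G$ is not large, and let $H\le G$ have finite index. Then $H$ is not large. A finite covering of a compact Kähler manifold is compact Kähler. A finite covering of a normal variety is a normal variety, by the Riemann existence theorem. So $H'$ is finitely generated by Proposition 5.1, and $H/H''$ is virtually nilpotent by (III). Proposition 4.1 gives alternative 2.

Suppose that $G$ is large. Then some normal subgroup $H$ of finite index surjects onto a non-abelian free group, hence onto the metabelian group $\mathbb Z\wr\mathbb Z$. So $G/H''$ is elementary amenable and not virtually nilpotent, and alternative 2 fails.

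Finally, an elementary amenable group is not large. Taking $K=1$ in alternative 2 gives the last assertion of Theorem A. ∎

## 6. Further consequences

The first corollary extends to nilpotent quotients the criterion of Delzant and Rogov for abelian quotients.

**Corollary 6.1.** *Let $V$ be a compact Kähler manifold or a smooth quasi-projective variety, and let $\varphi:\pi_1(V)\to N$ be a surjection onto a nilpotent group. Then $\ker\varphi$ fails to be finitely generated if and only if, for some nonzero $\chi:N\to\mathbb R$, the character $\chi\circ\varphi$ is pulled back along a fibration of $V$ over a hyperbolic orbicurve.*

*Proof.* By Theorem B, $\ker\varphi$ is finitely generated if and only if $\varphi^{-1}(N')$ is. Apply (I) and (II). ∎

**Corollary 6.2.** *Let $G$ be as in Theorem A. If $G$ is not large, for instance if it is amenable, then every term of its derived series and of its lower central series is finitely generated.*

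*Proof.* The quotients by these terms are solvable, so Theorem A applies. ∎

**Corollary 6.3.** *A smooth projective variety with elementary amenable fundamental group has holomorphically convex universal cover.*

*Proof.* Katzarkov [Ka] proved this for virtually nilpotent fundamental groups. Apply Theorem A. ∎
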